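\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\X}{\mathfrak X}
\newcommand{\RR}{\mathcal R}
\newcommand{\m}{\mathbf m}
\newcommand{\ee}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\gl}{\operatorname{gl}}
\title[Bijective arithmetic codings of expansive $\Z^2$-actions]{Bijective arithmetic codings of expansive $\Z^2$-actions, and shifts of finite type}
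\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Expansive action, shadowing, shift of finite type, homoclinic point, bijective arithmetic coding}

\begin{document}

\begin{abstract}
We prove that every expansive $\Z^2$-action with the shadowing property is the image of a shift of finite type under a map which never identifies two arrays differing in finitely many places. In particular, the map preserves entropy. This is a two-parameter counterpart of Bowen's coding theorem. For an expansive $\Z^2$-action by automorphisms of a compact abelian group with completely positive entropy the map can be made one-to-one almost everywhere. This solves for $\Z^2$ the problem left open by Einsiedler and Schmidt in 1997. We deduce that an expansive algebraic $\Z^2$-action has a bijective arithmetic coding if and only if it is defined by a single Laurent polynomial, and that the restrictions on the digits can then be taken of finite type.
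\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic automorphism of a torus is, up to a negligible set, a topological Markov chain. This fact goes back to Adler and Weiss \cite{AdWe} and Sinai \cite{Sin}. Bowen's proof \cite{Bow} needs only two properties of the map, expansiveness and shadowing (see \cite{Ru}). Vershik \cite{Ver} proposed to make the coding arithmetic, by expanding the points of the torus in series
\begin{equation}\label{phi}
\varphi_\bt(\e)=\sum_\m\e_\m T^{-\m}\bt
\end{equation}
with integer digits $\e_\m$ along the orbit of a homoclinic point $\bt$. For the 2-torus Sidorov and Vershik \cite{SidVer} showed that such a coding can be bijective almost everywhere exactly when the matrix is conjugate to a companion matrix, and they parametrized the bijective codings by units. For one automorphism in higher dimensions see \cite{KenVer}, \cite{Sch2}.

The series \eqref{phi} makes equal sense for $d$ commuting automorphisms of a compact group. Einsiedler and Schmidt \cite{EinSch} used it to construct symbolic covers of equal entropy for a general class of expansive $\Z^d$-actions with completely positive entropy. For $d=1$ their covers are sofic. For $d\ge2$ they could prove this only in examples. Related covers come from the sandpile model \cite{SchVb}, and symbolic representations which are not claimed to be sofic are known in great generality \cite{LiSch}. The survey \cite[\S6]{LinSch2} quotes a single $\Z^2$-example and, in the course of its study of the Heisenberg group, asks for general conditions under which a cover can be made (a) of finite type or sofic, (b) of equal entropy, (c) one-to-one almost everywhere (Problem~6.6 there).

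The difficulty is to have (a) together with (b) or (c). Pseudo-orbits give a cover of finite type whose entropy is too large. Bowen removes the excess by cutting rectangles along the past and the future, and an array in the plane has neither. We obtain all three properties for $\Z^2$, and the first two without any group structure. The following statement collects Theorems \ref{cover}, \ref{residual}, \ref{ae} and~\ref{arith}.

\begin{main}
Let $T$ be an expansive $\Z^2$-action with the shadowing property on a compact metric space $X$. (Every expansive $\Z^2$-action by automorphisms of a compact abelian group has this property.)
\begin{enumerate}
\item[I.] There are a shift of finite type $Y$ and a factor map $\pi:Y\to X$ such that any two distinct arrays with the same image differ in infinitely many places. The map $\pi$ preserves the topological entropy and the entropy of every invariant measure.
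\item[II.] If the points homoclinic to some finite orbit are dense in $X$, then $\pi$ can be chosen one-to-one over a dense $G_\delta$ set.
\item[III.] If $T$ acts by automorphisms of a compact abelian group and has completely positive entropy, then $\pi$ can be chosen one-to-one over a set of full Haar measure. The shift $Y$ then has a unique measure of maximal entropy, and this measure is Bernoulli.
\item[IV.] An expansive $\Z^2$-action by automorphisms of a compact abelian group has a bijective arithmetic coding if and only if it is algebraically conjugate to the shift on $X_f=\{x\in\TT^{\Z^2}:f*x=0\}$, where $f$ is an integer Laurent polynomial without zeros on the unit torus. The digits can then be taken from a shift of finite type, and the bijective codings by this shift correspond to the units of $\Z[u_1^{\pm1},u_2^{\pm1}]/(f)$.
\end{enumerate}
\end{main}

Here is the plan of the proof. Approximations to a point $x$ travel along the streets of a periodic planar network and are recomputed at every crossing. The codes of $x$ are the self-consistent states of the network. Two codes can differ in finitely many places only if a chain of borderline decisions closes up into a loop which supports itself. We arrange that such chains never cross. A loop is then a simple closed curve, its tangent turns by $\pm2\pi$, and one additional bit along the chain excludes it. Avoiding the crossings costs precision. The main technical result, Theorem~\ref{cross}, shows that for streets of length of order $L$ the cost is subexponential in $L$, whereas expansiveness returns an exponential amount.

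Several tools are borrowed. The metric of Section~1 is that of \cite{Fa} and \cite{MeyTs}, and the boundary count in Lemma~\ref{coord} follows an idea of Ma\~n\'e used in \cite{MeyTs}. Shifted cubical grids and separation of scales are standard in dimension theory \cite{Os}, \cite{BelDr}. The sign attached to a full turn is familiar from \cite{KacWa}, and local recognition of connectivity in the plane from \cite{Rei}. A percolation argument for bijectivity already occurs in \cite{EinSch}.

The alphabets we obtain are very large, and we do not claim that $Y$ is topologically transitive. The case $d\ge3$ is not settled here.

\section{Basic notions and the two problems}

\subsection{Covers and arithmetic codings}
On $\Z^2$ and $\R^k$ we use the maximum norm $|\cdot|$, and on products the maximum metric. For $F\subset\Z^2$ let $F^{+s}$ be the set of sites at distance at most $s$ from $F$. The distance from a real number to $\Z$ is denoted by $\|\cdot\|$, and $\ee$ always runs over the two basis vectors of $\Z^2$.

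A continuous $\Z^2$-action $T$ on a compact metric space $(X,\rho)$ is \emph{expansive} if for some $c_0>0$ the inequalities $\rho(T^\m x,T^\m y)\le2c_0$, $\m\in\Z^2$, force $x=y$. It has the \emph{shadowing property} if for every $\epsilon>0$ there is $\epsilon'>0$ with the following property: whenever $\rho(T^\ee z_\m,z_{\m+\ee})\le\epsilon'$ for all $\m$ and $\ee$, some $x$ satisfies $\rho(T^\m x,z_\m)\le\epsilon$ for all $\m$. Two points are \emph{homoclinic} if $\rho(T^\m x,T^\m y)\to0$ as $|\m|\to\infty$. A \emph{shift of finite type} is a set of arrays over a finite alphabet defined by forbidding finitely many finite patterns. A \emph{factor map} is a continuous equivariant surjection.

\begin{definition}
A factor map defined on a shift has \emph{no diamonds} if it never identifies two distinct arrays which differ in finitely many places.
\end{definition}

This is the natural substitute for being finite-to-one, which is impossible when $X$ has infinite dimension.

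\begin{problem}[covers of finite type]
To represent an expansive action with shadowing as the image of a shift of finite type under a factor map with no diamonds.
\end{problem}

An action is \emph{algebraic} if $X$ is a compact abelian group and the $T^\m$ are automorphisms. In this case $\rho$ is taken translation invariant, and ``homoclinic'' means homoclinic to zero. For an expansive algebraic action, a homoclinic point $\bt$ and a bounded integer array $\e$, the series \eqref{phi} converges geometrically by Lemma~\ref{metric} below.

\begin{definition}
An \emph{arithmetic coding} is a pair $(\varphi_\bt,\X)$, where $\X$ is a closed shift-invariant set of arrays over a finite set of nonnegative integers and $\varphi_\bt(\X)=X$. It is \emph{bijective} if Haar-almost every point has exactly one preimage in $\X$.
\end{definition}

\begin{problem}[bijective codings]
To make the cover one-to-one almost everywhere, and to find all expansive algebraic actions which have a bijective arithmetic coding with $\X$ of finite type.
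\end{problem}

Problem~1 is solved in Sections 2 and 3, and Problem~2 in Section~4.

\subsection{Metrics, coordinates and grids}
Let $T$ be expansive. We say that $x$ and $y$ \emph{agree on} $F$ if $\rho(T^\m x,T^\m y)\le c_0$ for all $\m\in F$. Let $N_F(x,y)$ be the least $s\ge0$ such that they do not agree on $F^{+s}$, and put $N_F(x,x)=\infty$.

\begin{lemma}\label{metric}
There are $\lambda>1$ and a compatible metric $\delta$ on $X$ such that for every finite nonempty $F$ the metric $\delta_F(x,y)=\max_{\m\in F}\delta(T^\m x,T^\m y)$ satisfies
\begin{equation}\label{hyp}
\tfrac14\lambda^{-N_F}\le\delta_F\le\lambda^{-N_F}.
\end{equation}
For an algebraic action $\delta$ is translation invariant.
\end{lemma}

\begin{proof}
By compactness there is $s\ge1$ such that the inequalities $\rho(T^\m x,T^\m y)\le2c_0$, $|\m|\le s$, imply $\rho(x,y)\le c_0$. Hence $N=N_{\{0\}}$ satisfies $N(x,z)\ge\min(N(x,y),N(y,z))-s$. For $\lambda=2^{1/s}$ the function $q=\lambda^{-N}$ obeys $q(x,z)\le2\max(q(x,y),q(y,z))$. By Frink's lemma \cite{Fr}, the infimum $\delta(x,y)$ of $\sum q(x_i,x_{i+1})$ over finite sequences from $x$ to $y$ lies between $q/4$ and $q$. This metric is compatible, since $N(x,y)\to\infty$ if and only if $\rho(x,y)\to0$. Finally, $N_F(x,y)=\min_{\m\in F}N(T^\m x,T^\m y)$.
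\end{proof}

\begin{lemma}\label{coord}
There is an integer $C$ with the following property. Let $L\ge1$ be an integer, let $F$ be a union of at most $100$ squares of side at most $20L$, and let $n=CL$, $k=n^2$ and $\lambda^{-L}\le r\le1$.
\begin{enumerate}
\item There is a map $\psi:X\to[0,n]^k$ with $|\psi(x)-\psi(y)|\le(n/r)\delta_F(x,y)$, such that $|\psi(x)-\psi(y)|\le1$ implies that $x,y$ agree on $F$ and $\delta_F(x,y)\le r$.
\item If $r\le1/C$, every $\delta_F$-ball of radius $2r$ is covered by $2^n$ balls of radius $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\le L$ be the least nonnegative integer with $\lambda^{-s}\le r$.

(1) Fix a finite $\frac1{20}$-dense set $E$ in $(X,\delta)$. Take as coordinates the $O(L^2)$ functions $10\,\delta(T^\m x,p)$ with $\m\in F^{+s}$ and $p\in E$, repeating some of them to get $k$ in all. By \eqref{hyp} their Lipschitz constants with respect to $\delta_F$ are at most $40\lambda^s\le40\lambda/r$. If $|\psi(x)-\psi(y)|\le1$, then $\delta(T^\m x,T^\m y)\le\frac15$ for $\m\in F^{+s}$. By \eqref{hyp} the points agree on $F^{+s}$, and so $\delta_F(x,y)\le r$.

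(2) Fix an integer $s'$ with $\lambda^{s'}\ge16\lambda$. For large $C$ we have $s\ge s'$. Two points of the ball are at distance at most $4r<\frac14\lambda^{s'-s}$, so they agree on $F^{+(s-s')}$. The remaining part of $F^{+s}$ has $O(L)$ sites. Fix a finite partition of $X$ into sets of $\rho$-diameter at most $c_0$, and sort the points $x$ of the ball by the atoms containing $T^\m x$ at these sites. There are $2^{O(L)}$ classes, and points of one class agree on $F^{+s}$.
\end{proof}

For $z\in\R^k$ and $\theta\in\R/\Z$ put
\[
D(z,\theta)=\min_i\|z_i-\theta\|.
\]
This function is 1-Lipschitz in $z$. The components of the set where it is positive are open unit cubes, which we call \emph{$\theta$-cubes}. We will often use two facts.
\begin{enumerate}
\item[(G1)] If $|z-z'|<D(z,\theta)$, then $z$ and $z'$ lie in the same $\theta$-cube.
\item[(G2)] Among $M$ equally spaced values $\theta\in\R/\Z$, at most $k$ satisfy $D(z,\theta)<1/(2M)$. Indeed, each coordinate of $z$ accounts for at most one.
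\end{enumerate}

\section{Exchanging two variables without a crossing}

Imagine that data about $a$ arrive from the left and data about $b$ from the right, and that a row of $J$ receivers must each learn the pair $(a,b)$ approximately. The lines of dependence do not cross if, near every pair, the receivers on the left are sensitive only to $a$ and those on the right only to $b$. We show that this can be arranged at a subexponential loss of precision. There is no dynamics in this section.

Let $n$ be a large integer, $k=n^2$ and $\eta=\exp(-n^{2/3})$. An \emph{$\eta$-chain} is a finite sequence whose consecutive points are at distance at most $\eta$.

\begin{definition}
A compact metric space is \emph{$n$-regular} if for every $r\in[\eta,1]$ the following hold.
\begin{enumerate}
\item[(R1)] There is an $(n/r)$-Lipschitz map $\psi_r$ into $[0,n]^k$ such that $|\psi_r(a)-\psi_r(a')|\le1$ implies $\dist(a,a')\le r$.
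\item[(R2)] Every ball of radius $2r$ is covered by $2^n$ balls of radius $r$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{cross}
Let $n$ exceed an absolute constant, let $A$ and $B$ be $n$-regular, and let $J\ge1$. There are maps $\Phi_1,\dots,\Phi_J$ of $A\times B$ into itself, moving each point by at most $1$, with the following property. For every product set $U\times V$ of diameter less than $\eta/(4J)$ there is $j_0$ such that on $U\times V$ the value $\Phi_j(a,b)$ does not depend on $b$ for $j<j_0$, and does not depend on $a$ for $j>j_0$.
\end{theorem}

The maps are not required to be continuous. The proof takes the rest of the section.

\subsection{A random colouring}
Put
\[
r_0=n^{-3},\qquad \ell=\lceil n^{3/5}\rceil,\qquad M=\lceil e^{\sqrt n}\rceil,\qquad \Theta=\tfrac1{k+1}\Z/\Z,
\]
and let $\psi$ be the map $\psi_{r_0}$ of $A$. A \emph{cell} is a $\theta$-cube, $\theta\in\Theta$, which meets $\psi(A)$. For such a cell $\alpha$ put
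\[
\beta_\alpha(a)=\min\bigl(1,\max(0,\,4(k+1)D(\psi(a),\theta)-1)\bigr)
\]
if $\psi(a)\in\alpha$, and $\beta_\alpha(a)=0$ otherwise. The function $\beta_\alpha$ is $n^7$-Lipschitz, and the set $\{\beta_\alpha>0\}$ has diameter at most $r_0$. By (G2), at each point some $\beta_\alpha$ equals 1.

Suppose that the cells are given colours $\chi(\alpha)\in\{1,\dots,M\}$. For a set $\mathcal C$ of colours, call $a$ \emph{$\mathcal C$-heavy} if $\beta_\alpha(a)>0$ for at least $\ell$ cells $\alpha$ with colours in $\mathcal C$.

\begin{lemma}\label{colour}
There is a colouring such that, for every set $\mathcal C$ of $k$ colours, the ends of any $\eta$-chain of $\mathcal C$-heavy points are at distance at most $\frac12$.
\end{lemma}

\begin{proof}
Take a maximal subset of $A$ with mutual distances greater than $n^{-7}$, and call it the net. By (R1) it has at most $n^k$ points. Applying (R2) $\lceil\log_2(8n^4)\rceil$ times, we see that a ball of radius $4r_0$ contains at most $n^{5n}$ of them.

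A \emph{track} consists of net points $p_1,\dots,p_k$ with $\dist(p_i,p_{i+1})\le4r_0$ and, for each $i$, of $\ell$ cells containing $\psi(p_i)$, all $k\ell$ cells being distinct. There are at most $n^k(n^{5n}(k+1)^\ell)^k$ tracks. Colour the cells uniformly and independently. The probability that some track uses at most $k$ colours does not exceed
\[
n^k\bigl(n^{5n}(k+1)^\ell\bigr)^kM^k\Bigl(\frac kM\Bigr)^{k\ell}
=\Bigl[n^{5n+1}M\Bigl(\frac{k(k+1)}M\Bigr)^\ell\Bigr]^k .
\]
This is less than 1, because $\ell\log M\ge n^{11/10}$. Fix a colouring in which every track uses more than $k$ colours.

Suppose that an $\eta$-chain of $\mathcal C$-heavy points has ends more than $\frac12$ apart. Let $a^1$ be its first point, and let $a^{i+1}$ be the successor of the last point of the chain within $r_0$ of $a^i$. Then $\dist(a^i,a^{i+1})\le2r_0$. Since $2kr_0=2/n$, the process yields $k$ points, and their mutual distances exceed $r_0$. For each $i$ choose $\ell$ cells which make $a^i$ heavy; all these cells are distinct. Let $p_i$ be a net point within $n^{-7}$ of $a^i$. Then $|\psi(p_i)-\psi(a^i)|\le n^{-3}<1/(4(k+1))$, so by (G1) the cells chosen for $a^i$ contain $\psi(p_i)$. We have found a track with all colours in $\mathcal C$, a contradiction.
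\end{proof}

\subsection{A partition of the product}

\begin{proposition}\label{PQ}
There is a partition $A\times B=P\cup Q$ with the following properties.
\begin{enumerate}
\item If $(a_i)$ is an $\eta$-chain and all $(a_i,b)$ lie in $Q$, then the ends of $(a_i)$ are at distance at most $\frac12$.
\item If $(b_i)$ is an $\eta$-chain, the $a_i$ are within $\eta$ of one another, and all $(a_i,b_i)$ lie in $P$, then the ends of $(b_i)$ are at distance at most $\frac12$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $\psi_r$ denotes the maps of $B$. With the colouring of Lemma~\ref{colour} put
\[
w_c(b)=\max\bigl(0,\,1-2MD(\psi_{1/2}(b),c/M)\bigr),\qquad
h_\alpha(a,b)=\min\bigl(\beta_\alpha(a),w_{\chi(\alpha)}(b)\bigr).
\]
By (G2), for each $b$ at most $k$ colours $c$ have $w_c(b)>0$. Let $g_1\ge\dots\ge g_\ell$ be the $\ell$ largest of the values $h_\alpha$, with zeros added if necessary. All $h_\alpha$ and $g_j$ are Lipschitz with constant $\Lambda=4Mn$. Put
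\[
\xi=\frac1{32\ell(k+1)},\qquad s_j=\frac{\xi}{4\Lambda}\,n^{-4j}\quad(0\le j\le\ell+1).
\]
Since $\log(1/s_{\ell+1})=O(n^{3/5}\log n)$, all $s_j$ exceed $\eta$. For $\theta\in\Theta$ and $1\le j\le\ell$ let
\begin{align*}
H_\theta&=\Bigl\{y\in\R:\|16\ell y-\theta\|\le\tfrac1{4(k+1)}\Bigr\},\\
E_{j,\theta}&=\Bigl\{b\in B:D(\psi_{s_j}(b),\theta)\ge\tfrac1{2(k+1)}\Bigr\}.
\end{align*}
The set $H_\theta$ consists of intervals of length $\xi$ repeated with period $1/(16\ell)$, and distinct sets $H_\theta$ are at distance at least $\xi$. For each $j$ the sets $E_{j,\theta}$ cover $B$, by (G2). Define
\[
P=\{g_1\le\tfrac12\}\cup\bigcup_{j,\theta}\{(a,b):g_j(a,b)\in H_\theta,\ b\in E_{j,\theta}\},
\]
and let $Q$ be the complement.

(1) For each $j$ choose $\theta$ with $b\in E_{j,\theta}$. Along the chain $g_j$ avoids $H_\theta$ and moves in steps of size at most $\Lambda\eta<\xi$. Hence each $g_j$ varies by less than $1/(16\ell)$.

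If $g_\ell\ge\frac14$ at the first point, then $g_\ell>0$ throughout. All $a_i$ are then $\mathcal C$-heavy for a set $\mathcal C$ of $k$ colours containing those with $w_c(b)>0$, and Lemma~\ref{colour} applies.

Otherwise, as $g_1>\frac12$ on $Q$, at the first point $g_j-g_{j+1}>1/(4\ell)$ for some $j<\ell$. Let $y$ be the midpoint of this gap. Along the chain no $h_\alpha$ takes a value within $1/(16\ell)$ of $y$. So a function $h_\alpha$ which starts above $y$ stays above $y$, and the chain lies in the set $\{\beta_\alpha>0\}$, of diameter at most $r_0$.

(2) First we show that, for any $\theta_1,\dots,\theta_\ell$ and $E_j=E_{j,\theta_j}$,
\begin{equation}\label{union}
\text{every $\eta$-chain in $E_j\cup\dots\cup E_\ell$ has diameter at most $2s_j$.}
\end{equation}
We use downward induction, the case $j=\ell+1$ being vacuous. A stretch of the chain outside $E_j$ has diameter at most $2s_{j+1}$, so we may assume that the chain visits $E_j$. Consecutive visits are at distance at most $4s_{j+1}$, and their images under $\psi_{s_j}$ differ by at most $4n^{-3}<1/(2(k+1))$. By (G1) all these images lie in one cube, so the visits form a set of diameter at most $s_j$. Every other point is within $3s_{j+1}$ of a visit. This proves \eqref{union}.

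Now suppose that the ends of $(b_i)$ are more than $\frac12$ apart. Choose $\alpha$ with $\beta_\alpha=1$ at the first of the points $a_i$, and let $c=\chi(\alpha)$. The images of the two ends under $\psi_{1/2}$ do not lie in one $(c/M)$-cube. By (G1), $D(\psi_{1/2}(b_i),c/M)\le2n\eta$ for some $i$, and so $g_1(a_i,b_i)\ge h_\alpha(a_i,b_i)\ge1-\Lambda\eta$.

One of the ends is more than $\frac14$ away from $b_i$. Follow the chain from $b_i$ towards it, and stop just before it first leaves the closed $s_0$-ball about $b_i$. This subchain has diameter greater than $s_0-\eta>2s_1$. The corresponding pairs are within $s_0$ of $(a_i,b_i)$. On them $g_1>\frac12$, and each $g_j$ varies by at most $2\Lambda s_0<\xi$, so it meets at most one set $H_{\theta_j}$. As the pairs belong to $P$, the subchain lies in $E_{1,\theta_1}\cup\dots\cup E_{\ell,\theta_\ell}$. This contradicts \eqref{union}.
\end{proof}

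\begin{proof}[Proof of Theorem \ref{cross}]
Let $\kappa=\min(1,\dist(\cdot,P))$. For each $a$, split the set $\{b:\kappa(a,b)<\eta/4\}$ into classes of points joined by $\eta/2$-chains inside this set. Choose a point in each class, and let $b'(a,b)$ be the point chosen in the class of $b$. Each pair along such a chain is within $\eta/4$ of a point of $P$, and Proposition~\ref{PQ}(2) applies to these points. Thus $\dist(b,b')\le\frac12+\frac\eta2\le1$.

Similarly, for each $b$ split $\{a:(a,b)\in Q\}$ into classes by means of $\eta$-chains, and let $a'(a,b)$ be a point chosen in the class of $a$. By Proposition~\ref{PQ}(1), $\dist(a,a')\le\frac12$. Put
\[
P_j=\Bigl\{\kappa\le\frac{(J-j)\eta}{4J}\Bigr\},\qquad
\Phi_j(a,b)=\begin{cases}(a,\,b'(a,b)),&(a,b)\in P_j,\\(a'(a,b),\,b),&(a,b)\notin P_j.\end{cases}
\]
This makes sense because $P\subset P_j$. Given $U\times V$, let $j_0$ be the least $j$ with $U\times V\not\subset P_j$, or $j_0=J$ if there is none. For $j<j_0$ the first formula applies on all of $U\times V$, and for each $a\in U$ the set $V$ lies in one class. The oscillation of $\kappa$ on $U\times V$ is less than $\eta/(4J)$. Hence for $j>j_0$ the second formula applies on all of $U\times V$, and for each $b\in V$ the set $U$ lies in one class.
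\end{proof}

\section{Covers of finite type without diamonds}

Throughout this section $T$ is expansive and has the shadowing property.

\subsection{Streets and lanes}
Orient the horizontal lines of the square lattice alternately east and west, and the vertical lines alternately north and south. This orientation is invariant under $2\Z^2$. We call the oriented edges \emph{streets}. Two perpendicular streets enter each vertex $v$ and two leave it. Looking along the sum of their two directions, we distinguish the left and the right incoming street, and likewise the outgoing ones. Let $v'$ and $v''$ be the vertices from which the left and the right incoming streets start.

Let $\len(w,v)$ be the length of a shortest oriented path from $w$ to $v$. It equals 2 or 4 for each of the four diagonal neighbours $w$ of $v$. For a large integer $L$ put
\[
G_v=\bigcup_{\len(w,v)\le4}\{\m\in\Z^2:|\m-4Lw|\le(7-\len(w,v))L\},\qquad F_v=G_v^{+L}.
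\]
Both sets are unions of at most 41 squares. The sets $F_v$ cover $\Z^2$, and $F_v$ lies within $20L$ of $4Lv$. We have
\begin{equation}\label{nest}
F_v\subset G_{v'}\cup G_{v''}.
\end{equation}
Indeed, for $w\ne v$ a shortest path to $v$ arrives from $v'$ or $v''$, so the square of $F_v$ centred at $4Lw$ is one of the squares of $G_{v'}$ or $G_{v''}$. The square centred at $4Lv$ is covered by the four squares of $F_v$ which correspond to the diagonal neighbours.

Take $n=CL$ and $k=n^2$ as in Lemma~\ref{coord}, and put
\[
\eta=e^{-n^{2/3}},\quad \nu=4(k+2),\quad K=2k\nu,\quad \gamma=K^{-3},\quad \zeta=4n\lambda^{-L/2}.
\]
We choose $L$ so large that Theorem~\ref{cross} applies and
\begin{equation}\label{large}
2\lambda^{-L/2}<\frac\eta{8K},\qquad \zeta<\frac\gamma{16K}.
\end{equation}
This is possible because $K$ is polynomial in $L$ and $\log(1/\eta)=O(L^{2/3})$.

For $v\in\{0,1\}^2$ let $\psi_v$ be the map of Lemma~\ref{coord}(1) for $F=F_v$ and $r=1$. Put $\psi_{v+w}=\psi_v\circ T^{4Lw}$ for $w\in2\Z^2$. Fix any $\tau\in\R/\Z$; it will be specified in Section~4.

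Divide every street into $K$ \emph{lanes}, numbered $1,\dots,K$ from left to right. For a lane $u$ with number $c$ leaving $v$ put
\[
D_u(x)=D(\psi_v(x),\tau+c/K).
\]
If $D_u(x)>0$, let $Z_u(x)$ be the $(\tau+c/K)$-cube containing $\psi_v(x)$. In a \emph{configuration} $\sigma$ each lane $u$ is either \emph{blank} or \emph{filled} with one of the finitely many cubes $Z_u(x)$, $x\in X$.

\begin{definition}
The state of a lane $u$ \emph{fits} $x$ if either it is blank and $D_u(x)\le6\gamma$, or it equals $Z_u(x)$ and $D_u(x)\ge\gamma$. It \emph{fits strictly} if the same holds with $5\gamma$ and $2\gamma$ in place of $6\gamma$ and $\gamma$. An \emph{input} at $v$ is an assignment of states to the $2K$ incoming lanes. It is \emph{$x$-good} if every filled lane $u$ carries $Z_u(x)$ and each of the two streets has at most $k+1$ blank lanes.
\end{definition}

By (G2), a street which fits $x$ has at most $k$ blank lanes. So an input which fits $x$ is $x$-good, and it remains $x$-good after one lane is erased.

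\subsection{The local rule}
We define a rule which computes the states of the lanes leaving $v$ from the input at $v$. It suffices to do so for $v\in\{0,1\}^2$ and to repeat the rule periodically.

Let $A$ and $B$ be the space $X$ with the metrics $\lambda^{L/2}\delta_{G_{v'}}$ and $\lambda^{L/2}\delta_{G_{v''}}$ respectively. By Lemma~\ref{coord} and \eqref{large} both are $n$-regular. Take the maps $\Phi_j$ of Theorem~\ref{cross} with $J=2K$. Let $\gl(a,b)$ be a point $q\in X$ which minimizes the distance from $(q,q)$ to $(a,b)$ in $A\times B$. For each possible state $Z$ of a filled incoming lane $u$ fix a point $p_Z$ with $Z_u(p_Z)=Z$.

Denote the outgoing lanes by $j=1,\dots,2K$, from left to right. For $q\in X$ put
\begin{gather*}
\omega_j(q)=\min\bigl(1,\max(0,\,7-D_j(q)/\gamma)\bigr),\qquad \Omega_j(q)=\sum_{i<j}\omega_i(q),\\
W_j(q)=\bigl\{c\in\Z:|c/\nu-\Omega_j(q)-\tfrac12|\le\tfrac14\bigr\}.
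\end{gather*}
Consider a pair of filled incoming lanes, one in the left street, with number $c$ and state $Z$, and one in the right street, with number $c'$ and state $Z'$. Let $q=\gl\,\Phi_j(p_Z,p_{Z'})$. The pair \emph{supports} $j$ if
\[
D_j(q)\ge4\gamma,\qquad\text{or}\qquad D_j(q)\ge3\gamma\ \text{ and }\ c,c'\in W_j(q).
\]
If no pair supports $j$, the rule leaves $j$ blank. Otherwise it fills $j$ with $Z_j(q)$, computed from the lexicographically first supporting pair. Let $\Psi$ be the map on configurations which applies the rule at all vertices at once.

\begin{proposition}\label{gate}
Let $x\in X$, and consider only $x$-good inputs at $v$.
\begin{enumerate}
\item The resulting state of every outgoing lane fits $x$ strictly.
\item There are sets $I_1(x),\dots,I_{2K}(x)$ of incoming lanes, possibly empty, such that for $j<j'$ all of $I_j(x)$ lies strictly to the left of all of $I_{j'}(x)$, and the following holds. If one input fills $j$, and every lane of $I_j(x)$ filled in this input is filled in a second input, then the second input fills $j$ too.
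\end{enumerate}
\end{proposition}

\begin{proof}
Let $U\subset A$ and $V\subset B$ be the closed balls of radius $\lambda^{-L/2}$ about $x$. If $Z=Z_u(x)$ for a left incoming lane $u$, then $p_Z$ agrees with $x$ on $F_{v'}=G_{v'}^{+L}$, so $p_Z\in U$ by \eqref{hyp}. Likewise $p_{Z'}\in V$. By \eqref{large}, Theorem~\ref{cross} gives an index $j_0$ for $U\times V$.

The point $\Phi_j(p_Z,p_{Z'})$ is within 2 of $(x,x)$. Hence each point $q$ used by the rule is within 4 of $x$ in both $A$ and $B$. By \eqref{nest} we get $\delta_{F_v}(q,x)\le4\lambda^{-L/2}$, and therefore
\begin{equation}\label{close}
|\psi_v(q)-\psi_v(x)|\le\zeta,\qquad|\Omega_j(q)-\Omega_j(x)|\le2K\zeta/\gamma<\tfrac18.
\end{equation}

(1) If a pair supports $j$, then \eqref{close} and (G1) give $D_j(x)\ge2\gamma$ and $Z_j(q)=Z_j(x)$. If $D_j(x)>5\gamma$, then every pair supports $j$, and pairs exist since $K>k+1$.

(2) If $D_j(x)>5\gamma$, then $j$ is always filled, and we put $I_j(x)=\emptyset$. Let $D_j(x)\le5\gamma$, so that $\omega_j(x)=1$. Define $W_j^-$ and $W_j^+$ like $W_j(x)$, with $\frac18$ and $\frac38$ in place of $\frac14$. By \eqref{close},
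\[
W_j^-\subset W_j(q)\subset W_j^+
\]
for every $q$ used by the rule. By (G2) we have $\sum_i\omega_i(x)\le2k$, so $W_j^+\subset\{1,\dots,K\}$. The set $W_j^-$ has at least $\nu/4=k+2$ elements. Thus \emph{each incoming street has a filled lane with number in $W_j^-$.}

It follows that $j$ is always filled if $D_j(x)>3\gamma+\zeta$. It is never filled if $D_j(x)<3\gamma-\zeta$. In both cases put $I_j(x)=\emptyset$.

There remain the lanes $j$ with $|D_j(x)-3\gamma|\le\zeta$. For them $D_j(q)<4\gamma$, so a supporting pair has both numbers in $W_j^+$. Let $I_j(x)$ consist of the lanes with numbers in $W_j^+$ in the left street if $j<j_0$, in the right street if $j>j_0$, and in both streets if $j=j_0$.

For $j=j_0$, a pair which supports $j$ in the first input is present in the second. For $j<j_0$ the point $q$ does not depend on the right lane of the pair. So we may keep the left lane and replace the right one by a lane filled in the second input with number in $W_j^-$; the new pair still supports $j$. The case $j>j_0$ is symmetric.

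Finally, if $j<j'$ are two of these remaining lanes, then $\Omega_{j'}(x)\ge\Omega_j(x)+1$, so $\max W_j^+<\min W_{j'}^+$. Moreover, it cannot happen that $I_j(x)$ meets the right street while $I_{j'}(x)$ meets the left one. This gives the required order.
\end{proof}

From now on we write $I_u(x)$ for the set attached to a lane $u$ at the vertex which $u$ leaves. For a fixed $x$ these sets are pairwise disjoint.

Let $\Sigma$ be the set of configurations $\sigma=\Psi\sigma$ which fit some point $x$ on all lanes. If a street leaving $v$ fits two points, it has a filled lane, and so the points agree on $F_v$. Hence $x$ is unique; we denote it by $\pi_0(\sigma)$. Fitting is a closed condition, so $\Sigma$ is compact and $\pi_0$ is continuous.

\begin{lemma}\label{sft}
The set $\Sigma$ is defined by finitely many local conditions, repeated with periods $2\Z^2$.
\end{lemma}

\begin{proof}
Let $\Sigma_R\supset\Sigma$ consist of the configurations $\sigma=\Psi\sigma$ such that for each $v$ there is a point $x_v$ which $\sigma$ fits on all lanes leaving vertices within distance $R$ of $v$. This set is defined by local conditions. We show that $\Sigma_R=\Sigma$ for large $R$.

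Choose $\epsilon>0$ such that, for every $v$, the inequalities $\rho(T^\m x,T^\m x')\le2\epsilon$, $\m\in F_v$, imply $|\psi_v(x)-\psi_v(x')|<\gamma$. Let $\sigma\in\Sigma_R$. Let $v(\m)$ be the coordinatewise integer part of $\m/(4L)$, and put $z_\m=T^\m x_{v(\m)}$. If $|v-v(\m)|\le6$, then $x_v$ and $x_{v(\m)}$ agree on all $F_w$ with $|w-v(\m)|\le R-6$. By expansiveness,
\[
\rho(T^\m x_v,z_\m)\to0\quad\text{as }R\to\infty,
\]
uniformly in $\sigma$ and in such $\m$, $v$. Taking $v=v(\m-\ee)$, we see that for large $R$ the shadowing property applies to $(z_\m)$. We get $x$ with $\rho(T^\m x,z_\m)\le\epsilon$ for all $\m$, and hence, for large $R$, $\rho(T^\m x,T^\m x_v)\le2\epsilon$ whenever $\m\in F_v$. So $|\psi_v(x)-\psi_v(x_v)|<\gamma$. By Proposition~\ref{gate}(1) the lanes leaving $v$ fit $x_v$ strictly. Therefore they fit $x$.
\end{proof}

\subsection{Cycles and marks}
Let $\sigma\in\Sigma$, let the lane $u$ enter a vertex, and let $u'$ leave it. Draw an \emph{arrow} $u\to u'$ if $u'$ is filled in $\sigma$, but the rule leaves it blank once $u$ is erased. The arrows are determined locally by $\sigma$. With $x=\pi_0(\sigma)$, Proposition~\ref{gate} gives
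\begin{equation}\label{arrow}
u\to u'\quad\Longrightarrow\quad u\in I_{u'}(x)\ \text{ and }\ D_{u'}(x)\le5\gamma.
\end{equation}
In particular, at most one arrow starts at each lane.

\begin{definition}
A \emph{marking} of $\sigma$ assigns to each lane $u$ a residue $\vartheta(u)\in\Z/8\Z$ so that:
\begin{enumerate}
\item $\vartheta(u)\bmod4$ is the direction of $u$, counted in right angles from the east;
\item $\vartheta(u')-\vartheta(u)\in\{0,\pm1\}$ whenever $u\to u'$;
\item $\vartheta(u)\in\{0,1,2,3\}$ if no arrow starts at $u$.
\end{enumerate}
\end{definition}

Lanes joined by an arrow have equal or perpendicular directions. So each of the two marks which (1) allows at one end of an arrow is compatible with exactly one mark at the other end.

\begin{lemma}\label{mark}
A configuration $\sigma\in\Sigma$ has a marking if and only if its arrows form no oriented cycle.
\end{lemma}

\begin{proof}
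Suppose there is no oriented cycle. Since at most one arrow starts at each lane, every component of the graph of arrows is a tree, with at most one lane at which no arrow starts. Mark this lane according to (1) and (3), or any one lane according to (1) if there is no such lane, and extend along the tree.

Conversely, suppose there is a cycle. Draw the vertices as small squares, the lanes as parallel segments joining their sides, and the arrows as chords of the squares. Two arrows of the cycle in one square end at different lanes. By \eqref{arrow} and Proposition~\ref{gate}(2) they start at different lanes, in the same left-to-right order, and so the chords are disjoint. Thus the cycle is a simple closed polygon, and its exterior angles add up to $\pm2\pi$ \cite{Ho}.

A chord $u\to u'$ makes an acute angle with the direction of $u$ and with that of $u'$. Hence the two exterior angles at its ends add up to the turn from $u$ to $u'$, which is $0$ or $\pm1$ right angle. For a marking this turn equals $\vartheta(u')-\vartheta(u)$ modulo 8. Summing over the cycle gives $\pm4\equiv0\pmod8$, which is false.
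\end{proof}

Let $Y_0$ be the set of marked configurations $(\sigma,\vartheta)$, and extend $\pi_0$ to $Y_0$ by ignoring the marks. We index the translate $\{0,1\}^2+w$, $w\in2\Z^2$, by the vector $4Lw$ of the lattice $\Gamma=8L\Z^2$, and regard the states and marks of the lanes leaving these four vertices as one symbol. By Lemma~\ref{sft}, $Y_0$ is then a shift of finite type over $\Gamma$, and $\pi_0$ is $\Gamma$-equivariant.

\begin{proposition}\label{onto}
The map $\pi_0:Y_0\to X$ is surjective.
\end{proposition}

\begin{proof}
Fix $x$. Each lane has one or two states which fit $x$. Put blank below filled. The configurations which fit $x$ then form a complete lattice, and by Proposition~\ref{gate} $\Psi$ is a monotone map of this lattice into itself. By the Knaster--Tarski theorem there is a least configuration $\sigma$ with $\Psi\sigma\le\sigma$, and it is fixed by $\Psi$.

Suppose that the arrows of $\sigma$ form a cycle, and erase all lanes of the cycle. By \eqref{arrow} the new configuration $\sigma'<\sigma$ still fits $x$. Monotonicity gives $\Psi\sigma'\le\sigma$. It also shows that $\Psi\sigma'$ is blank on each lane of the cycle, since the preceding lane has been erased. Hence $\Psi\sigma'\le\sigma'$, contrary to the choice of $\sigma$. By Lemma~\ref{mark}, $\sigma$ has a marking.
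\end{proof}

Call a vertex $v$ \emph{$x$-live} if $D_u(x)\le6\gamma$ for some lane $u$ leaving $v$. Connectedness of sets of vertices refers to the unoriented square lattice.

\begin{proposition}\label{differ}
If two distinct points of $Y_0$ have the same image $x$, then there is an infinite connected set of $x$-live vertices, each having an outgoing lane on which the two points differ.
\end{proposition}

\begin{proof}
Let the points be $(\sigma,\vartheta)$ and $(\sigma',\vartheta')$. Suppose first that $\sigma\ne\sigma'$. Since both fit $x$, we may assume that the set $\Delta$ of lanes filled in $\sigma$ and blank in $\sigma'$ is nonempty. The vertices which these lanes leave are $x$-live. Take a connected component of the set of these vertices, and let $\Delta_0$ be the set of lanes of $\Delta$ leaving its vertices. We must show that $\Delta_0$ is infinite.

By Proposition~\ref{gate}(2), for each $u'\in\Delta_0$ the set $I_{u'}(x)\cap\Delta$ is nonempty. It lies in $\Delta_0$, and these sets are pairwise disjoint. If $\Delta_0$ is finite, each of them consists of a single lane $u$, and $u'\mapsto u$ is a permutation of $\Delta_0$. After $u$ is erased from $\sigma$, every filled lane of $I_{u'}(x)$ is filled in $\sigma'$. As $u'$ is blank in $\sigma'$, Proposition~\ref{gate}(2) shows that $u\to u'$ is an arrow of $\sigma$. So $\sigma$ has a cycle, contrary to Lemma~\ref{mark}.

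Now let $\sigma=\sigma'$ and $\vartheta(u)\ne\vartheta'(u)$. Then an arrow starts at $u$, and the marks differ at its other end as well. Continuing, we obtain an infinite path of arrows along which the marks differ. It has no repetitions, by Lemma~\ref{mark}. By \eqref{arrow} all its lanes after the first leave $x$-live vertices.
\end{proof}

\subsection{Passing to the whole group}

\begin{theorem}\label{cover}
There are a shift of finite type $Y$ over $\Z^2$ and a factor map $\pi:Y\to X$ with no diamonds. It preserves the entropy of every invariant measure and the topological entropy. A point $x$ has exactly one preimage if for no $\m$ is there an infinite connected set of $T^\m x$-live vertices.
\end{theorem}

\begin{proof}
For an array $y$ on $\Z^2$ over the alphabet of $Y_0$ put $y^{(\m)}=(y_{\m+\mathbf h})_{\mathbf h\in\Gamma}$. Let $Y$ consist of the arrays such that, for all $\m$ and $\ee$,
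\begin{equation}\label{induce}
y^{(\m)}\in Y_0,\qquad\pi_0(y^{(\m+\ee)})=T^\ee\pi_0(y^{(\m)}),
\end{equation}
and put $\pi(y)=\pi_0(y^{(0)})$. This map is continuous and $\Z^2$-equivariant.

The restriction of $T$ to $\Gamma$ is expansive. Hence for some $c_1>0$ the equalities in \eqref{induce} hold as soon as their two sides are at distance less than $c_1$ for all $\m$. In $Y_0\times Y_0$ there is a clopen set between the closed set where the two sides are equal and the open set where they are at distance less than $c_1$. Membership in it depends on finitely many symbols. So $Y$ is of finite type.

The fibre $\pi^{-1}(x)$ is the product of the fibres $\pi_0^{-1}(T^\m x)$ over representatives $\m$ of $\Z^2/\Gamma$. Propositions \ref{onto} and \ref{differ} therefore give surjectivity, the absence of diamonds and the last assertion.

Choose $R$ such that the forbidden patterns of $Y$ fit in a window of radius $R$, and arrays equal on the central window of radius $R$ have images within $c_0$. Let $Q$ be a square of side $N$, and let $y,y'\in\pi^{-1}(x)$ coincide on $Q^{+2R}\setminus Q$. The array $y''$ equal to $y'$ on $Q$ and to $y$ elsewhere coincides with $y$ or $y'$ on each window. So $y''\in Y$, and $\pi(y'')=x$ by expansiveness. As there are no diamonds, $y''=y$. Thus each fibre shows at most $e^{O(N)}$ patterns on $Q$, and every invariant measure on $Y$ has zero entropy relative to $X$. By the Abramov--Rokhlin formula \cite{WaZh} its entropy equals that of its image. The variational principle gives the equality of the topological entropies.
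\end{proof}

\begin{remark}
The rank of the group was used in two essential ways. The boundary of a square of side $L$ has $O(L)$ sites (Lemma~\ref{coord}), and a simple closed curve in the plane makes exactly one turn (Lemma~\ref{mark}). We know no substitute for the second fact in rank three. Compare \cite{GlaMit}, where a condition on connected components is shown not to be sofic for $d\ge3$.
\end{remark}

\section{Bijective codings}

\subsection{Bijectivity almost everywhere}
We now choose $\tau$. Let $\mathcal N_v$ be the set of $x$ such that $D_u(x)\le7\gamma$ for some lane $u$ leaving $v$. For fixed $x$ and $v$, the values of $\tau$ for which $x\in\mathcal N_v$ are covered by $kK$ arcs of length $14\gamma$. Let $\mu$ be an invariant probability measure on $X$. By Fubini's theorem, applied to the four vertices of $\{0,1\}^2$, and by periodicity, we can choose $\tau$ so that
\begin{equation}\label{rare}
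\mu(\mathcal N_v)\le p_0:=56\gamma kK\quad\text{for all }v.
\end{equation}
Note that $p_0\to0$ as $L\to\infty$.

\begin{theorem}\label{residual}
Suppose that the points homoclinic to points of a finite orbit $O$ are dense in $X$. Then the map of Theorem~\ref{cover} can be chosen one-to-one over a dense $G_\delta$ set.
\end{theorem}

\begin{proof}
Take $L$ with $p_0<1/|O|$, and let $\mu$ be uniform on $O$. By \eqref{rare} no $\mathcal N_v$ meets $O$. If $x$ is homoclinic to $o\in O$, then $|\psi_v(x)-\psi_v(o)|\to0$ as $|v|\to\infty$, so only finitely many vertices are $x$-live. The same holds for each $T^\m x$, and so $x$ has one preimage. The set of points with one preimage is a $G_\delta$, since the diameter of the fibre is upper semicontinuous.
\end{proof}

We will use the following known facts about expansive algebraic $\Z^2$-actions.
\begin{enumerate}
\item[(A1)] Such an action has completely positive entropy with respect to Haar measure if and only if its homoclinic points are dense \cite[Theorem 4.2]{LinSch1}.
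\item[(A2)] In that case, for each $\epsilon>0$ there is $s$ such that for every square $Q$ and every $z\in X$ some $h\in X$ satisfies $\rho(T^\m h,T^\m z)<\epsilon$ for $\m\in Q$ and $\rho(T^\m h,0)<\epsilon$ for $\m\notin Q^{+s}$ \cite[Theorem 5.2]{LinSch1}.
\item[(A3)] In that case Haar measure is the only measure of maximal entropy \cite{LinSchWa}, and it is Bernoulli \cite{RudSch}.
\end{enumerate}

\begin{theorem}\label{ae}
Let $T$ be an expansive algebraic $\Z^2$-action with completely positive entropy. Then the map of Theorem~\ref{cover} can be chosen one-to-one over a set of full Haar measure. The shift $Y$ then has a unique measure of maximal entropy. The map $\pi$ is a metric isomorphism of this measure with Haar measure, so the measure is Bernoulli.
\end{theorem}

\begin{proof}
The action has the shadowing property by Proposition~\ref{shadow}. Let $\mu$ be Haar measure. Take $L$ large, in particular larger than the number $s$ which (A2) gives for $\epsilon=c_0/2$, and choose $\tau$ as in \eqref{rare}. We claim that for vertices $v_1,\dots,v_t$ at mutual distances at least 12
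\begin{equation}\label{peierls}
\mu\{x:v_1,\dots,v_t\text{ are $x$-live}\}\le p_0^t.
\end{equation}

Let $Q_i\supset F_{v_i}^{+L}$ be the square of radius $21L$ about $4Lv_i$. Let $x,z_1,\dots,z_t$ be independent with law $\mu$. By (A2) there is a point $h_i$ which agrees with $z_i$ on $Q_i$ and with $0$ outside $Q_i^{+L}$. We may take $h_i$ to be a Borel function of $z_i$, by applying (A2) to one point from each atom of a sufficiently fine finite partition of $X$.

For $j\ne i$ the distance from $F_{v_i}$ to $Q_j^{+L}$ is at least $4L|v_i-v_j|-42L\ge L|v_i-v_j|/2$. Put $x'=x+h_1+\dots+h_t$. By \eqref{hyp} and the translation invariance of $\delta$,
\[
\delta_{F_{v_i}}(x',x+z_i)\le\lambda^{-L}+\sum_{w\in\Z^2,\ |w|\ge12}\lambda^{-L|w|/2}<\frac\gamma n
\]
for large $L$. So if $v_i$ is $x'$-live, then $x+z_i\in\mathcal N_{v_i}$. The point $x'$ has law $\mu$, and the points $x+z_i$ are independent with law $\mu$. This proves \eqref{peierls}.

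There are at most $4^N$ self-avoiding paths with $N$ vertices from a given vertex. Each contains at least $N/23^2$ vertices at mutual distances at least 12. If $L$ is so large that $p_0<4^{-529}$, then \eqref{peierls} shows that for almost every $x$ there is no infinite connected set of $x$-live vertices. By Theorem~\ref{cover} almost every point has one preimage.

Consequently Haar measure has exactly one lift to $Y$, and $\pi$ is an isomorphism for this lift. Since $\pi$ preserves the entropy of every invariant measure, the remaining assertions follow from (A3).
\end{proof}

\begin{remark}
The images of the one-symbol cylinders of $Y$ are finitely many closed sets which cover $X$. Their pairwise intersections, and hence their boundaries, have measure zero. In this sense they form a Markov partition for $T$.
\end{remark}

\subsection{Arithmetic codings}
Identify the ring $\RR=\Z[u_1^{\pm1},u_2^{\pm1}]$ with the finitely supported integer arrays, acting on other arrays by convolution. Call $f\in\RR$ \emph{hyperbolic} if it has no zeros with $|u_1|=|u_2|=1$. By Wiener's lemma such an $f$ has a convolution inverse $f^{-1}\in\ell^1(\Z^2)$. The shift $(T^\m x)_{\mathbf j}=x_{\mathbf j+\m}$ on
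\[
X_f=\{x\in\TT^{\Z^2}:f*x=0\},\qquad\TT=\R/\Z,
\]
is then expansive, its dual module is $\RR/(f)$, and $\bt_f=f^{-1}\bmod1$ is a homoclinic point. We have $\varphi_{\bt_f}(\e)=f^{-1}*\e\bmod1$. If $\tilde x$ is a bounded real lift of $x\in X_f$, then $\e=f*\tilde x$ is an integer array and $\varphi_{\bt_f}(\e)=x$. Truncating $\e$, we see that the homoclinic points are dense, so (A1)--(A3) apply to $X_f$.

\begin{example}
Let $f=5-u_1-u_1^{-1}-u_2-u_2^{-1}$. The array $(1+u_1)f$ has entries 4 at two adjacent sites and $-1$ at their six neighbours. It is the difference of two finitely supported arrays with digits $0,\dots,4$, and these have the same image. So even with five digits there are diamonds, and restrictions on the digits are needed.
\end{example}

The next theorem is the counterpart for $\Z^2$ of the companion matrix criterion and of the parametrization by units in \cite{SidVer}.

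\begin{theorem}\label{arith}
\begin{enumerate}
\item[I.] For every hyperbolic $f$ there is a shift of finite type $\X_f$ such that $(\varphi_{\bt_f},\X_f)$ is a bijective arithmetic coding of $X_f$. It has no diamonds and preserves entropy.
\item[II.] The pair $(\varphi_\bt,\X_f)$ is a bijective arithmetic coding of $X_f$ if and only if $\bt=g*\bt_f$, where $g$ is a unit of $\RR/(f)$. Distinct units give distinct points $\bt$.
\item[III.] Every expansive algebraic $\Z^2$-action which has a bijective arithmetic coding is algebraically conjugate to some $X_f$ with $f$ hyperbolic.
\end{enumerate}
\end{theorem}

\begin{proof}
I. Let $\pi:Y\to X_f$ be given by Theorem~\ref{ae}, and let $S$ be the shift on $Y$. As $Y$ is zero-dimensional, the continuous map $y\mapsto\pi(y)_0\in\TT$ has a continuous lift $l:Y\to\R$. Add to $l$ widely spaced integers depending on the symbol $y_0$, so that $l(y)$ determines $y_0$. Put $\tilde y_\m=l(S^\m y)$ and $\e(y)=f*\tilde y$.

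The map $y\mapsto\e(y)$ is continuous and equivariant, and its values are uniformly bounded integer arrays. It is injective, since $f^{-1}*\e(y)=\tilde y$ determines $y$. Its image $\X_f$ is conjugate to $Y$, and therefore is of finite type. Also $\varphi_{\bt_f}(\e(y))=\pi(y)$. Finally, adding an integer $N$ to $l$ adds $Nf(1,1)$ to all digits. As $f(1,1)\ne0$, we can make the digits nonnegative.

II. A homoclinic point $\bt$ has a real lift which tends to zero at infinity. Its convolution with $f$ is an integer array tending to zero, that is, an element $g\in\RR$. So $\bt=g*\bt_f$, and $g$ is unique modulo $f$. We have $\varphi_\bt(\e)=g*\varphi_{\bt_f}(\e)$. Since $\varphi_{\bt_f}$ maps $\X_f$ onto $X_f$ and is bijective almost everywhere, $\varphi_\bt$ is a bijective coding if and only if convolution with $g$ is an automorphism of $X_f$. By duality this means that $g$ is a unit of $\RR/(f)$.

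III. Let $(\varphi_\bt,\X)$ be a bijective arithmetic coding of $X$. By Lemma~\ref{module}, $X\subset(\TT^q)^{\Z^2}$, and some hyperbolic $g$ annihilates $X$. As in II, $\bt$ is the reduction modulo 1 of $g^{-1}*\mathbf a$ with $\mathbf a\in\RR^q$. Cancelling common factors, we write this as $f^{-1}*(a_1,\dots,a_q)$, where $f$ divides $g$ and $f,a_1,\dots,a_q$ have no common divisor other than units. Then $f$ is hyperbolic, and
\[
\varphi_\bt=\Pi\circ\varphi_{\bt_f},\qquad\text{where }\Pi(x)=(a_1*x,\dots,a_q*x).
\]
It follows that $\Pi$ is a homomorphism of $X_f$ onto $X$.

Its kernel is dual to $\RR/(f,a_1,\dots,a_q)$. By \cite{LinSchWa}, the action dual to $\RR/\mathfrak a$ has zero entropy if the ideal $\mathfrak a$ lies in no proper principal ideal, and entropy is additive in exact sequences. So $X_f$ and $X$ have the same entropy. The closed invariant set $\varphi_{\bt_f}(\X)\subset X_f$ is mapped onto $X$, and so it has this entropy too. By expansiveness it carries a measure of maximal entropy, and by (A3) it is all of $X_f$. Hence every point of $X$ has at least $|\ker\Pi|$ preimages in $\X$. Since the coding is bijective, $\Pi$ is an isomorphism.
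\end{proof}

\begin{remark}
The entropy of $X_f$ is the logarithmic Mahler measure of $f$ \cite{LinSchWa}. So for every hyperbolic $f$ in two variables this number is the entropy of a shift of finite type whose unique measure of maximal entropy is Bernoulli.
\end{remark}

\appendix
\section{Algebraic actions and shadowing}

Here we prove the two auxiliary statements used in Section~4. We make no claim of novelty for them. For principal actions of arbitrary countable groups the second is due to Meyerovitch \cite{Mey}.

\begin{lemma}\label{module}
An expansive algebraic $\Z^2$-action is algebraically conjugate to the shift on $X=\{x\in(\TT^q)^{\Z^2}:A*x=0\}$, where $A$ is a finite matrix over $\RR$. There are a hyperbolic $g\in\RR$ and a matrix $H$ over $\RR$ with $HA=gI$.
\end{lemma}

\begin{proof}
By the criterion of expansiveness \cite[\S\S5--6]{Sch1}, the dual module is finitely generated, and the elements of its annihilator have no common zero on the unit torus. Since $\RR$ is Noetherian, the module is the quotient of $\RR^q$ by the rows of a finite matrix $A$, and the annihilator has finitely many generators $g_i$. The polynomial $g=\sum_ig_i(u_1,u_2)g_i(u_1^{-1},u_2^{-1})$ is positive on the unit torus and lies in the annihilator. The latter means that the rows of $gI$ are combinations of the rows of $A$.
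\end{proof}

\begin{proposition}\label{shadow}
Every expansive algebraic $\Z^2$-action has the shadowing property.
\end{proposition}

\begin{proof}
Let $\rho(T^\ee z_\m,z_{\m+\ee})\le\epsilon'$ for all $\m$ and $\ee$. ``Small'' will mean tending to zero uniformly as $\epsilon'\to0$. Let $y_\m\in\TT^q$ be the coordinate of $z_\m$ at the origin. On any fixed finite window the difference between $z_\m$ and the shift of $y$ by $\m$ is small. In particular $A*y$ is small modulo 1. For a bounded real lift $\tilde y$ of $y$ we thus have $A*\tilde y=v+e$, where $v$ is an integer array and $e$ is small.

The matrix $B=gI-AH$ satisfies $BA=0$. So $B*e=-B*v$ is both small and integral, and hence zero. Therefore the small array $e'=g^{-1}*H*e$ satisfies $A*e'=e$. The point $x=\tilde y-e'\bmod1$ lies in $X$, and $x-y$ is small. It follows that $\rho(T^\m x,z_\m)$ is small, uniformly in $\m$.
\end{proof}

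\end{document}
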